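# Critical moments and an essential singularity for directed polymers in dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Junk and Lacoin on the growth of the critical moment of the directed polymer partition function. Our estimates are sharp up to constants in the whole weak disorder phase. At the critical point $\beta_c$ the growth is logarithmic. We also prove their prediction for the critical exponent of the moment Lyapunov exponents. Finally, we bound the quenched free energy near $\beta_c$ above and below by stretched exponentials.

## 1. Introduction

Let $d\ge3$. Let $(\omega_{n,x})_{n\ge1,x\in\mathbb Z^d}$ be i.i.d. and non-constant, with $\lambda(\beta)=\log\mathbb Ee^{\beta\omega}<\infty$ for all real $\beta$. Put $\eta_{n,x}=e^{\beta\omega_{n,x}-\lambda(\beta)}$. The normalized partition function is the martingale
$$W_n=E\Big[\prod_{i=1}^n\eta_{i,X_i}\Big],$$
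where $X$ is simple random walk. Define
$$\mathfrak f(\beta)=\lim_n\frac{\mathbb E\log W_n}{n},\qquad F_r(\beta)=\lim_n\frac{\log\mathbb EW_n^r}{n},\qquad p^*(\beta)=\sup\{r\ge1:\sup_n\mathbb EW_n^r<\infty\}.$$
Let $\beta_c=\sup\{\beta:\mathfrak f(\beta)=0\}$. We write
$$\gamma_r=\tfrac d2(r-1),\qquad p_c=1+\tfrac2d .$$

### Previous results

Junk and Lacoin [JL2] showed that for $\beta\le\beta_c$ the critical moment $\mathbb EW_n^{p^*}$ diverges and is $O(n)$. In [JL2, §2.5] they conjectured that, with $p=p^*(\beta)$ and $\kappa=\min(1,\gamma_p-1)$,
$$\mathbb EW_n^{p}=n^{\kappa+o(1)},\qquad F_p(\beta+u)=u^{1/\kappa+o(1)}\quad(u\downarrow0).$$
For $\kappa=0$ the second statement means decay faster than any power. The conjecture holds when $p=2$, where the moment is an exactly solvable pinning model. To my knowledge it was open in general. The local limit theorem of Junk [J], recently extended to the whole weak disorder phase in [JL4], concerns moments of order strictly below $p^*$.

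Lacoin [L2] proved that $|\mathfrak f(\beta_c+u)|$ vanishes faster than any power of $u$, as does $F_r(\beta_c+u)$ for $1<r<p_c$. In [L2, §2.4] he suggests that $|\mathfrak f(\beta_c+u)|=\exp(-u^{-a+o(1)})$ for some $a>0$. He poses the problem of finding any better upper bound, or any lower bound.

The function $p^*$ was known to be left-continuous [JL2]. In the range $p^*\le2$ it was known to be continuous, and strictly decreasing when $\omega$ has finite support [J]. The inequality $p^*>p_c$ on $(0,\beta_c)$ for general $\omega$ is announced in [JL4].

### Results

Constants may depend on $d$, on the law of $\omega$, and on the fixed finite value of $\beta$.

**Theorem 1.** Let $0<\beta\le\beta_c$, $p=p^*(\beta)$ and $\gamma=\gamma_p$. For $n\ge2$,
$$\mathbb EW_n^p\asymp\Phi(n):=\begin{cases}\log n,&\gamma=1,\\ n^{\gamma-1},&1<\gamma<2,\\ n/\log n,&\gamma=2,\\ n,&\gamma>2.\end{cases}$$

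**Theorem 2.** In the same setting, for small $u>0$,
$$F_p(\beta+u)\asymp\begin{cases}u^{1/(\gamma-1)},&1<\gamma<2,\\ u/\log(1/u),&\gamma=2,\\ u,&\gamma>2.\end{cases}$$
If $\gamma=1$, then $e^{-C/u}\le F_p(\beta+u)\le \exp(-cu^{-1/3})$.

In particular, $F_p$ is differentiable at its threshold if and only if $p\le1+4/d$. Moreover, $p^*$ is continuous and strictly decreasing on $(0,\beta_c]$, so $\gamma=1$ occurs only at $\beta_c$.

**Theorem 3.** If $\beta_c<\infty$, then for small $u>0$,
$$\exp(-Cu^{-2})\le|\mathfrak f(\beta_c+u)|\le\exp(-cu^{-1/3}).$$

Theorems 1 and 2 prove both parts of the Junk–Lacoin conjecture. Theorem 3 gives both bounds asked for by Lacoin. It confines his exponent $a$, if it exists, to $[1/3,2]$, but does not identify it.

### Method

Tsuchida [Ts] studies the differentiability of a spectral function at critical coupling for a semigroup that is not ultracontractive. He replaces regularity by compactness. The Stollmann–Voigt inequality [SV] bounds a potential by its Green potential times the energy, and Green-tightness makes the resulting embedding compact [Ta]. Differentiability then follows when the critical state has infinite mass.

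We transfer this idea to a Feynman–Kac operator on the space of polymer endpoint distributions, the state space used in [BC]. Its spectral function is $F_r$. We have no symmetric Dirichlet form here, so the analogues are proved directly. Lemma 1 is the Stollmann–Voigt inequality. Lemma 3 replaces the compact embedding: a fixed fraction of the energy lies on measures with a macroscopic atom. Time reversal then measures how much mass escapes from that set (Proposition 5). The outcome is a closed system of differential inequalities, in the spirit of [AN].

## 2. Setting and quoted results

Let $D$ be the transition operator of $X$, and let $\mathcal P$ be the set of finitely supported probability measures on $\mathbb Z^d$. For $\mu\in\mathcal P$ set
$$Z_0=\mu,\qquad Z_{n+1}(x)=\eta_{n+1,x}\,DZ_n(x),\qquad W_n=\|Z_n\|_1,\qquad \mu_n=Z_n/W_n .$$
We write $\mathbb E_\mu$ for this initial condition, and $\mathbb E=\mathbb E_{\delta_0}$. Let $(\mathcal F_n)$ be the natural filtration and $\theta_{j,y}$ the space-time shift of $\omega$. After a stopping time $\tau$, the process $Z_{\tau+n}/W_\tau$ is a copy of $Z$ started from $\mu_\tau$. Put
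$$V_q(\mu)=\|\mu\|_q^q,\qquad I(\mu)=\|D\mu\|_2^2,\qquad\sigma^2=\operatorname{Var}\eta .$$
The $L^2$ threshold $\beta_2$ is defined so that $\beta>\beta_2$ if and only if $\sigma^2\sum_{k\ge1}\|D^k\delta_0\|_2^2>1$.

We use the following known results.

* **(K1)** [JL1, JL2, JL3] For $\beta\le\beta_c$, the limit $W_\infty$ is positive a.s. and $p^*\ge p_c$. If $\beta_c<\infty$, then $p^*(\beta_c)=p_c$. For $\beta\le\beta_2$ we have $p^*\ge2$.
* **(K2)** [JL2, Theorem 2.1 and §2.4] For $0<\beta\le\beta_c$, $p^*$ is finite and left-continuous, and $\mathbb P(W_\infty>t)\asymp t^{-p^*}$ as $t\to\infty$. For $r>1$, $F_r(\beta)>0$ if and only if $r>p^*$.
* **(K3)** [J, JL4] For $\beta\le\beta_c$ and $1<q<p^*\wedge2$, we have $\mathbb E\|Z_n\|_q^q\le C(n+1)^{-\gamma_q}$.
* **(K4)** [L2, Proposition 3.1] For small $u>0$, $|\mathfrak f(\beta_c+u)|\le C F_{p_c}(\beta_c+u)^{1/2}$.

The appendix gives a short proof of (K3). Its constant is locally uniform in $q$, by Hölder interpolation with $q=1$.

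For $r>1$, $0<s<1$ and $\phi:\mathcal P\to[0,\infty)$, define
$$T\phi(\mu)=\mathbb E_\mu[W_1^r\phi(\mu_1)],\qquad G_s=\sum_{n\ge0}s^nT^n,\qquad \Pi_s(\phi)=G_s\phi(\delta_0).$$
We regard $\Pi_s$ as a measure on $\mathcal P$. With $m_n=\mathbb EW_n^r$ and $a_n=\mathbb E\|Z_n\|_r^r$, put
$$M_r(\beta,s)=(1-s)\sum_ns^nm_n,\qquad A_r(\beta,s)=\sum_ns^na_n=\Pi_s(V_r),\qquad L=\frac1{1-s}.$$
We omit arguments that are fixed, and allow $s=1$ in $A_r$.

Since $Z_n$ is linear in $\mu$, Jensen's inequality gives
$$\mathbb E_\mu W_n^r\le m_n,\qquad\mathbb E_\mu\|Z_n\|_r^r\le a_n. \tag{1}$$
Thus the nondecreasing sequence $m_n$ is submultiplicative, and $m_n\ge e^{nF_r}$. Consequently
$$M(s)<\infty\iff s<e^{-F_r}. \tag{2}$$
As $(2n+1)^{-d(r-1)}m_n\le a_n\le m_n$, the series $A$ also has radius of convergence $e^{-F_r}$.

In Sections 3 and 4 we do not assume $\beta\le\beta_c$. Unless otherwise stated, constants there are uniform for $(\beta,r)$ in compact subsets of $(0,\infty)\times(1,\infty)$.

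## 3. Green potentials and tightness

Let $\rho_0=0$ and $\rho_{i+1}=\inf\{n>\rho_i:W_n/W_{\rho_i}\notin(\frac12,2)\}$. Define
$$\Gamma_s(\phi)=\sup_{\nu\in\mathcal P}\mathbb E_\nu\sum_{n<\rho_1}s^n\phi(\mu_n).$$
This Green potential does not depend on $r$. Since $W_n>\frac12$ for $n<\rho_1$, (1) gives
$$\Gamma_s(V_q)\le2^qA_q(s). \tag{3}$$

**Lemma 1.** For all $s\in(0,1)$ and $\phi\ge0$,
$$\sum_{i\ge0}\mathbb E[s^{\rho_i}W_{\rho_i}^r;\rho_i<\infty]\le CM(s),\qquad\Pi_s(\phi)\le C\,\Gamma_s(\phi)M(s).$$

*Proof.* The function $\Delta(x,y)=y^r-x^r-rx^{r-1}(y-x)$ is nonnegative. It is at least $cy^r$ when $y/x\notin(\frac12,2)$. By optional stopping,
$$m_n-1=\sum_{i\ge1}\mathbb E\Delta(W_{\rho_{i-1}\wedge n},W_{\rho_i\wedge n})\ge c\sum_{i\ge1}\mathbb E[W_{\rho_i}^r;\rho_i\le n].$$
Multiplying by $(1-s)s^n$ and summing gives the first bound. For the second, split time into the intervals $[\rho_i,\rho_{i+1})$. On each of them $W_n\le2W_{\rho_i}$, and we apply the Markov property at $\rho_i$. ∎

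**Lemma 2.** We have $\mathbb E_\mu W_1^r-1\asymp I(\mu)$ and $\mathbb E_\mu[W_1^r\log_+(W_1/2)]\le CI(\mu)$. For $s\ge\frac12$,
$$\Pi_s(I)\asymp M(s),\qquad\sup_\mu G_sI(\mu)\le CM(s). \tag{4}$$

*Proof.* Let $\xi=W_1-1=\sum_xD\mu(x)(\eta_{1,x}-1)$. Then $\mathbb E_\mu\xi^2=\sigma^2I$. By the Marcinkiewicz–Zygmund inequality, $\mathbb E_\mu|\xi|^k\le C_kI^{k/2}\le C_kI$ for $k\ge2$.

Both $\Delta(1,W_1)$ and $W_1^r\log_+(W_1/2)$ are at most $C(\xi^2+|\xi|^{r+2})$. This gives the upper bounds. Also $\Delta(1,W_1)\ge c\xi^2/(1+|\xi|)$, and Cauchy–Schwarz gives
$$\mathbb E_\mu\frac{\xi^2}{1+|\xi|}\ge\frac{(\mathbb E_\mu\xi^2)^2}{\mathbb E_\mu[\xi^2+|\xi|^3]}\ge cI.$$
So $T1-1\asymp I$. Summation by parts gives $(1-s)G_s1=1+sG_s(T1-1)$. Now (4) follows from (1) and $I(\delta_0)=1/(2d)$. ∎

Let $K_\delta=\{\mu\in\mathcal P:\|\mu\|_\infty\ge\delta\}$. On this set $V_q\ge\delta^q$ and $I\ge(\delta/2d)^2$.

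**Lemma 3 (tightness).** Assume one of the following:

* (a) $A_q(\beta,1)\le C_0$ for some $q\in(1,2)$;
* (b) $\beta>\beta_2$.

Then there are $\delta,c>0$ and $s_0\in[\frac12,1)$ such that
$$\Pi_s(K_\delta)\ge cM(s)\qquad\text{for }s_0\le s<e^{-F_r}.$$
In case (a) the constants also depend on $q$ and $C_0$. In case (b) they are uniform on compact subsets of $(\beta_2,\infty)\times(1,\infty)$.

*Proof.* (a) Outside $K_\delta$ we have $I\le V_2\le\delta^{2-q}V_q$. By (3), (4) and Lemma 1,
$$cM\le\Pi_s(I)\le\Pi_s(K_\delta)+CC_0\delta^{2-q}M.$$
Since $M<\infty$, it suffices to take $\delta$ small.

(b) We use a truncated two-replica Green function, an idea from [CH] that is also used in [JL1]. Let $J(f)=\sum_{k=1}^{k_0}\|D^kf\|_2^2$, with $k_0$ so large that $\sigma^2J(\delta_0)\ge1+c_0$ for some $c_0>0$. Then $I\le J\le k_0I$ on $\mathcal P$. As $J(D\mu)\ge J(\mu)-I(\mu)$,
$$\mathbb E_\mu J(Z_1)=J(D\mu)+\sigma^2J(\delta_0)I(\mu)\ge(1+c_0/k_0)J(\mu).$$

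The variable $J(Z_1)\le k_0\sum_x\eta_{1,x}^2D\mu(x)^2$ has $L^2$ norm at most $CJ(\mu)$. For $\mu\notin K_\delta$ we have $\mathbb P_\mu(|W_1-1|>\varepsilon)\le\sigma^2\delta/\varepsilon^2$. For such $\mu$, Cauchy–Schwarz therefore gives
$$TJ(\mu)=\mathbb E_\mu[W_1^{r-2}J(Z_1)]\ge\Big(\min_{|w-1|\le\varepsilon}w^{r-2}\Big)\Big(1+\frac{c_0}{k_0}-\frac{C\sqrt\delta}{\varepsilon}\Big)J(\mu).$$
Choosing $\varepsilon$ and then $\delta$ small, we get $TJ\ge(1+c_1)J$ outside $K_\delta$, with $c_1>0$. Hence
$$\infty>\Pi_s(J)\ge s\Pi_s(TJ)\ge s(1+c_1)\big(\Pi_s(J)-k_0\Pi_s(K_\delta)\big).$$
If $s_0(1+c_1)>1$, this yields $\Pi_s(K_\delta)\ge c\,\Pi_s(J)\ge c\,\Pi_s(I)$. Apply (4). ∎

## 4. Dependence on $\beta$ and $r$

Derivatives of $M$ are taken term by term.

**Lemma 4.** The quantity $m_n$ is nondecreasing in $\beta$ and in $r$. For $\frac12\le s<e^{-F_r}$,
$$\partial_rM\le CM^2, \tag{5}$$
$$c\,\Pi_s(V_{r\vee2})\,M\le\partial_\beta M\le C\,\Pi_s(V_{r\wedge2})\,M. \tag{6}$$
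If $r\le2$ and $s\le1$, then
$$A_r(\beta+u,s)\le2A_r(\beta,s)\qquad\text{for }0\le u\le c/A_r(\beta,s). \tag{7}$$

*Proof.* Monotonicity in $r$ follows from $w^r\log w\ge w-1$.

Let $\zeta$ be independent of $\omega$ with $\mathbb P(\zeta\ge n)=s^n$, so that $M=\mathbb EW_\zeta^r$. By (1), for a stopping time $\tau$,
$$\mathbb E[W_\zeta^r\mathbf 1_{\tau\le\zeta}\mid\mathcal F_\tau]\le s^\tau W_\tau^rM\quad\text{on }\{\tau<\infty\}.$$
Since $W_{\rho_i-1}\le2W_{\rho_{i-1}}$,
$$\log_+W_\zeta\le\log4\sum_{i\ge0}\mathbf 1_{\rho_i\le\zeta}+\sum_{n\ge1}\mathbf 1_{n\le\zeta}\log_+\frac{W_n}{2W_{n-1}}.$$
Multiply by $W_\zeta^r$ and take expectations. The first sum contributes at most $CM^2$ by Lemma 1. The second contributes at most $CM\,\Pi_s(I)\le CM^2$ by Lemma 2. This proves (5).

Next we show that, for constants $a\ge0$ and $b>0$,
$$\partial_\beta\mathbb E(a+b\eta)^r\asymp b^2(a+b)^{r-2}. \tag{8}$$
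By homogeneity assume $a+b=1$. Put $g(t)=(1+b(t-1))^{r-1}$ and $\eta_0=e^{\beta\lambda'(\beta)-\lambda(\beta)}\ge1$. Since $\mathbb E[\eta(\omega-\lambda')]=0$, the derivative equals
$$rb\,\mathbb E\big[\eta(\omega-\lambda')(g(\eta)-g(\eta_0))\big].$$
The integrand is nonnegative, and
$$cb\min(|t-\eta_0|,\tfrac12)\le|g(t)-g(\eta_0)|\le Cb(1+t)^r .$$
This proves (8).

For a site $(j,y)$ with $j\le n$, write $W_n=a+b\eta_{j,y}$ with $a,b$ independent of $\omega_{j,y}$. Here $b=f(y)U$, where $f=DZ_{j-1}$ and $U=W_{n-j}\circ\theta_{j,y}$. Put $S=a+b$. By the chain rule and (8),
$$\partial_\beta m_n\asymp\sum_{j=1}^n\sum_y\mathbb EQ_{j,y},\qquad Q_{j,y}=f(y)^2\,\mathbb E[U^2S^{r-2}\mid\mathcal F_{j-1}].$$

We have $S\ge f(y)U$. Also, $S$ is the average of $W_n$ over $\omega_{j,y}$, so $\mathbb E[S^r\mid\mathcal F_{j-1}]\le CW_{j-1}^rm_{n-j}$. For $r\ge2$, these facts and Hölder's inequality give
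$$f(y)^rm_{n-j}\le Q_{j,y}\le Cf(y)^2W_{j-1}^{r-2}m_{n-j}.$$
For $r<2$, the reverse Hölder inequality gives instead
$$cf(y)^2W_{j-1}^{r-2}m_{n-j}\le Q_{j,y}\le f(y)^rm_{n-j}.$$
Since $V_q(D\mu)\asymp V_q(\mu)$, summing over $y$, $j$ and $n$ proves (6).

Finally, apply (8) to $Z_n(x)$. Now $b=f(y)\,Z_{n-j}(x-y)\circ\theta_{j,y}$, and $b^2(a+b)^{r-2}\le b^r$ for $r\le2$. Hence $\partial_\beta a_n\le C\sum_{j=1}^na_{j-1}a_{n-j}$. Every partial sum $\tilde A$ of $A$ thus satisfies $\partial_\beta\tilde A\le C\tilde A^2$. Integrating gives (7). ∎

Inequalities (5) and (6) can be integrated up to the point where $M$ becomes infinite. Indeed, $F_r(\beta)=\inf_nn^{-1}\log m_n$ is upper semicontinuous, so $\{M<\infty\}$ is open by (2). On this set $M$ is locally absolutely continuous in each variable, by Tonelli's theorem. By Fatou's lemma, $1/M$ tends to $0$ at its boundary. In particular, with $1/\infty=0$,
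$$0\le\frac1{M_r}-\frac1{M_{r'}}\le C(r'-r)\qquad(r\le r'). \tag{9}$$

## 5. Dependence on $s$

Reverse the paths ending at $(k+1,x)$. This shows that, under $\mathbb P_\mu$, the variable $Z_{k+1}(x)$ has the law of $\eta\cdot D(\mu*Z_k')(x)$. Here $Z'$ starts from $\delta_0$ and is independent of $\eta$. Therefore
$$\mathbb E_\mu\|Z_{k+1}\|_r^r=\mathbb E\eta^r\cdot\mathbb E\|D(\mu*Z'_k)\|_r^r. \tag{10}$$
Apply this at time $j$ and sum over $j,k\ge0$ with weight $s^{j+k}$. Since $\sum_{j,k}s^{j+k}a_{j+k+1}=A'(s)$, we obtain the identity
$$A'(s)=\mathbb E\eta^r\iint\|D(\mu*\nu)\|_r^r\,\Pi_s(d\mu)\,\Pi_s(d\nu). \tag{11}$$

If $q_1,q_2>1$ and $q_1+q_2=r+1$, then
$$\|D(\mu*\nu)\|_r^r\le V_{q_1}(\mu)V_{q_2}(\nu). \tag{12}$$
To see this, define $r_i$ by $1-1/r_i=(q_i-1)/r$. Young's inequality gives $\|\mu*\nu\|_r\le\|\mu\|_{r_1}\|\nu\|_{r_2}$. Since $r_i\le q_i$, Jensen's inequality gives $V_{r_i}\le V_{q_i}^{(r_i-1)/(q_i-1)}$. This says $\|\cdot\|_{r_i}^r\le V_{q_i}$ on $\mathcal P$, and (12) follows.

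Let $B_\gamma(L)$ equal $L^{2-\gamma}$ if $\gamma<2$, $\log L$ if $\gamma=2$, and $1$ if $\gamma>2$.

**Proposition 5.** Fix $0<\beta\le\beta_c$ and let $p=p^*(\beta)$. There is $s_0<1$ such that, for $r=p$,
$$A_r'(s)\asymp M_r(s)^2B_{\gamma_r}(L),\qquad s_0\le s<e^{-F_r}.$$
If $p=p_c$, this holds uniformly for $r$ in a neighbourhood of $p$.

*Proof.* Lemma 3 applies at $\beta$. If $p>p_c$, then (a) holds for any $q\in(p_c,p\wedge2)$, by (K3). If $p=p_c<2$, then (b) holds, by (K1). Write $K=K_\delta$.

**Upper bound.** Let $\bar r=(r+1)/2$, so that $\gamma_{\bar r}=\gamma_r/2$. By (11), (12) and Lemma 1,
$$A'\le CM^2\,\Gamma_s(V_{\bar r})^2.$$
If $\gamma_r<2$, then (3) and (K3) give, for all $s\in(0,1)$,
$$\Gamma_s(V_{\bar r})\le CL^{1-\gamma_r/2}. \tag{13}$$
If $\gamma_r>2$, choose $q\in(p_c,\bar r\wedge2)$. Then $\Gamma_s(V_{\bar r})\le\Gamma_s(V_q)\le C$. This settles both cases.

Suppose $\gamma_r=2$. Choose $q_1\in(p_c,r\wedge2)$ and $q_2=r+1-q_1$. Then $\gamma_{q_1}=1+\varepsilon$ and $\gamma_{q_2}=1-\varepsilon$ for some $\varepsilon\in(0,1)$. Define $h(\mu)\ge1$ by $V_{q_1}=h^{-1-\varepsilon}$. Jensen's inequality gives $V_{q_2}\le h^{-1+\varepsilon}$. By Markov's inequality, (1) and (K3), for $t\ge1$,
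$$\Gamma_s(\mathbf 1_{h<2t})\le\sum_{n\ge1}\min\big(1,C(t/n)^{1+\varepsilon}\big)\le Ct.$$
Lemma 1 and the identity $\Pi_s(1)=LM$ now give $\Pi_s(h<2t)\le CM\min(t,L)$.

In (12), assign $q_1$ to the measure with the larger value of $h$. With $t,t'$ running over $1,2,4,\dots$, we get
$$A'\le CM^2\sum_{t'\le t}t^{-1-\varepsilon}\min(t,L)\,(t')^{\varepsilon}\le CM^2\sum_t\min(1,L/t)\le CM^2\log L.$$

**Lower bound.** By (K1), choose $c_1>0$ with $\mathbb P(\inf_nW_n<2c_1)\le\frac18$. Put $R^2=8/c_1$. Let $\mathcal C_t$ be the set of measures in $\mathcal P$ that give mass at least $\delta c_1/8$ to some ball of radius $R\sqrt t$. We claim that
$$\Pi_s(\mathcal C_t)\ge ctM\qquad(1\le t\le L). \tag{14}$$

Start from $\mu\in K$ with $\mu(z)\ge\delta$. Then $Z_k\ge\delta Z_k^z$, where $Z^z$ starts from $\delta_z$ and has total mass $W^z$. Let $N_k$ be the number of visits of $(\mu_j)_{0\le j\le k}$ to $K$. Fix $q\in(1,p)$.

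On the event $\mathcal E=\{\inf_nW_n^z\ge2c_1\}$ we have $N_\infty\le C\sum_jW_j^qI(\mu_j)$. By Lemma 2 and (1), this sum has mean at most $C\sup_n\mathbb EW_n^q<\infty$. So there is $k_1$, independent of $\mu$, with $\mathbb P_\mu(\mathcal E,N_\infty>k_1)\le\frac18$.

For $k\le t$, Markov's inequality shows that each of the events
$$\{W_k>8\},\qquad\Big\{\sum_{|x-z|>R\sqrt t}Z_k^z(x)>c_1\Big\}$$
has probability at most $\frac18$. Hence
$$\mathbb P_\mu\big(\mu_k\in\mathcal C_t,\ W_k\ge2\delta c_1,\ N_k\le k_1\big)\ge\tfrac12.$$

For each $n$, at most $k_1$ times $j\le n$ have both $\mu_j\in K$ and at most $k_1$ visits to $K$ during $[j,n]$. The Markov property at these times gives
$$k_1\Pi_s(\mathcal C_t)\ge\Pi_s(K)\sum_{k\le t}\tfrac12s^k(2\delta c_1)^r.$$
With Lemma 3, this proves (14).

If $\mu,\nu\in\mathcal C_t$, then $D(\mu*\nu)$ gives mass at least $c$ to a ball of radius $2R\sqrt t+1$. By Hölder's inequality, $\|D(\mu*\nu)\|_r^r\ge ct^{-\gamma_r}$. Summing a geometric series over dyadic $t$ gives
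$$\|D(\mu*\nu)\|_r^r\ge c\sum_{t\le L}t^{-\gamma_r}\mathbf 1_{\mathcal C_t}(\mu)\mathbf 1_{\mathcal C_t}(\nu).$$
By (11) and (14), $A'\ge cM^2\sum_{t\le L}t^{2-\gamma_r}\ge cM^2B_{\gamma_r}(L)$, where the sum is again dyadic. ∎

**Reduction of Theorem 1.** It suffices to prove
$$M_p(s)\asymp\Phi(L)\qquad(s\uparrow1). \tag{15}$$
Indeed, $s^nm_n\le M(s)$, and the choice $L=n$ gives $m_n\le C\Phi(n)$. Next take $L=n/R\ge3$. Since $\Phi(x)/x$ is nonincreasing for $x\ge3$,
$$c\,\Phi(L)\le M(s)\le m_n+C\Phi(L)\sum_{k>n}kL^{-2}e^{-k/L}.$$
The last sum is uniformly small when $R$ is large. Thus $m_n\ge c\,\Phi(n/R)\ge c'\Phi(n)$.

## 6. The case $p>p_c$

Fix $\beta$ with $p=p^*(\beta)>p_c$, and fix $q\in(p_c,p\wedge2)$. By (K3) and (7), $A_q(\cdot,1)$ is bounded on some interval $[\beta,\beta+u_0]$.

Fix $r>q$. Lemmas 1 and 3(a), with (3), show that $\Pi_s(V_{r\wedge2})$ and $\Pi_s(V_{r\vee2})$ are both comparable to $M_r$. By (6),
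$$A_r\asymp M_r,\qquad-\partial_\beta(1/M_r)\asymp1. \tag{16}$$
This holds uniformly on $[\beta,\beta+u_0]$, whenever $s\ge s_0$ and $M_r<\infty$.

Take $r=p$. By (K2), $M_p(\beta,s)$ is finite for $s<1$ and tends to infinity as $s\uparrow1$. Proposition 5 and (16) give $-(1/A_p)'\asymp B_\gamma(L)$. Since $\gamma>1$,
$$\frac1{M_p(s)}\asymp\frac1{A_p(s)}\asymp\int_s^1B_\gamma\Big(\frac1{1-t}\Big)dt\asymp\frac{B_\gamma(L)}L=\frac1{\Phi(L)}.$$
This is (15).

Now integrate the second relation in (16). For $u\le u_0$, the quantity $M_p(\beta+u,s)$ is finite if $u\Phi(L)\le c$, and infinite if $u\Phi(L)\ge C$. By (2), $F_p(\beta+u)$ is positive for small $u$, tends to zero, and satisfies
$$\Phi\big(1/F_p(\beta+u)\big)\asymp1/u.$$
This gives the estimates of Theorem 2 for $\gamma>1$.

For $r\in(q,p)$, the function $M_r(\beta,s)$ is bounded in $s$. By (16), so is $M_r(\beta+u,s)$ for small $u$. Hence $p^*(\beta+u)\ge r$, and $p^*$ is right-continuous at $\beta$.

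## 7. The case $p=p_c$

Fix $\beta$ with $p=p^*(\beta)=p_c$. Regard $A_r$ and $M_r$ as functions of $\ell=\log L$, and write a dot for $d/d\ell$. Let $\ell_0$ correspond to $s_0$. Proposition 5 becomes
$$\dot A_r(\ell)\asymp M_r(\ell)^2e^{-d(r-p)\ell/2}. \tag{17}$$
This holds uniformly for $r$ near $p$ and $\ell\ge\ell_0$, as long as $M_r(\ell)<\infty$.

**Step 1: $A_p\le C\ell^2M_p$ for large $\ell$.** Let $q=p-1/\ell$ and $\bar q=(q+1)/2$. The tail bound in (K2) gives $\sup_sM_q(s)\le\mathbb EW_\infty^q\le C\ell$.

Fix $\nu\in\mathcal P$ and put $b_n=\mathbb E_\nu[\|Z_n\|_q^q;n<\rho_1]$. If $n=j+k+1$, replace the event $\{n<\rho_1\}$ by the larger event $\{j<\rho_1\}$, on which $W_j<2$. Then (10) and (12) give
$$b_n\le C\,\mathbb E_\nu[V_{\bar q}(\mu_j);j<\rho_1]\;\mathbb E[W_k^qV_{\bar q}(\mu_k)].$$
Sum with weight $t^{j+k}$. Lemma 1 and (13), both with exponent $q$, yield
$$\sum_nnb_nt^{n-1}\le C\ell\,\Gamma_t(V_{\bar q})^2\le C\ell(1-t)^{\gamma_q-2}\le\frac{C\ell}{1-t}\qquad(0<t\le s).$$
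The last inequality uses $L^{1-\gamma_q}=e^{d/2}$. Integrating gives $\sum_nb_ns^n\le C\ell^2$, uniformly in $\nu$. Hence $\Gamma_s(V_p)\le\Gamma_s(V_q)\le C\ell^2$, and Lemma 1 completes the step.

**Step 2: upper bounds.** By (17) and Step 1, $\dot A_p\ge cA_p^2\ell^{-4}$. Since $F_p=0$, the function $A_p$ is finite for all $\ell$. Thus $1/A_p(\ell)\ge c\int_\ell^\infty x^{-4}dx$. Since $M_p$ is nondecreasing, (17) also gives $A_p(2\ell)\ge c\ell M_p(\ell)^2$. Therefore
$$A_p(\ell)\le C\ell^3,\qquad M_p(\ell)\le C\ell. \tag{18}$$

**Step 3: a ratio bound.** We show that, for $r$ near $p$ and $s_0\le s'\le s<e^{-F_r}$,
$$\frac{M_r(s)}{A_r(s)}\le C\,\frac{M_r(s')}{A_r(s')}. \tag{19}$$
On $K=K_\delta$ we have $G_{s'}V_r\ge\delta^rA_r(s')$. By (4), $G_{s'}\mathbf 1_K\le CM_r(s')$. So, with $\Lambda=CM_r(s')/A_r(s')$,
$$G_{s'}\mathbf 1_K\le\Lambda\,G_{s'}V_r\quad\text{on }K.$$
The Markov property at the first visit to $K$ extends this inequality to all of $\mathcal P$. Now apply the positive operator in the resolvent identity
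$$G_s=\big(1+(s-s')TG_s\big)G_{s'}.$$
We get $\Pi_s(K)\le\Lambda A_r(s)$, and Lemma 3 gives (19).

**Step 4: lower bound.** Fix $\ell>\ell_0$. Let $\varepsilon=c_2/M_p(\ell)$ and $r=p+\varepsilon$. If $c_2$ is small, then (17) applies to $r$, and (9) gives $M_r(\ell)\le2M_p(\ell)$.

By (K2), $F_r>0$. Hence $M_r(x)\to\infty$ as $x$ increases to some finite $\ell^*>\ell$. By Lemma 3, $A_r(x)\to\infty$ too. Using (17) and (19),
$$\frac1{A_r(\ell)}=\int_\ell^{\ell^*}\frac{\dot A_r}{A_r^2}\,dx\le C\,\frac{M_r(\ell)^2}{A_r(\ell)^2}\cdot\frac{e^{-d\varepsilon\ell/2}}\varepsilon.$$
Thus $A_r(\ell)\le CM_p(\ell)^3e^{-d\varepsilon\ell/2}$.

Let $y(\ell)=\int_{\ell_0}^\ell M_p(x)^2dx$. Since $M_r\ge M_p$, the lower bound in (17) gives $A_r(\ell)\ge ce^{-d\varepsilon\ell/2}y(\ell)$. The exponential factors cancel, leaving
$$y\le CM_p^3=C\dot y^{3/2}.$$
Hence $y(\ell)\ge c(\ell-\ell_0)^3$, and so $M_p(\ell)\ge c(\ell-\ell_0)$. Together with (18), this proves (15) and completes the proof of Theorem 1. ∎

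**End of the proof of Theorem 2.** By (7) and (18), $A_p(\beta+u,s)$ is finite for $\ell=cu^{-1/3}$. Therefore $F_p(\beta+u)\le-\log s\le2\exp(-cu^{-1/3})$.

For the lower bound, Lemma 3(b) and (6) give $\partial_\beta M_r\ge cM_r^2$ on $[\beta,\beta+1]$. This is uniform for $r$ near $p$ and $s$ near $1$, wherever $M_r$ is finite. If $r\le p$ and $M_r(\beta+u,s)<\infty$, then (9) and Step 4 give
$$cu\le\frac1{M_r(\beta,s)}\le\frac C\ell+C(p-r).$$
This fails for $r=p-c_3u$ and $\ell=C_3/u$, if $c_3$ is small and $C_3$ is large. By (2),
$$F_p(\beta+u)\ge F_{p-c_3u}(\beta+u)\ge e^{-C_3/u}. \tag{20}$$

We have now shown, for every $\beta\in(0,\beta_c]$, that $F_{p^*(\beta)}(\beta')>0$ when $\beta'>\beta$. By (K2), $p^*$ is strictly decreasing. In particular $p^*>p_c$ on $(0,\beta_c)$, where Section 6 gives right-continuity. Left-continuity is part of (K2). ∎

## 8. Proof of Theorem 3

The upper bound follows from Theorem 2 and (K4).

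For the lower bound, we turn (20) into a tail estimate at a controlled level. We then use size-biasing and coarse-graining, as in [L1, JL1]. Take $\beta=\beta_c+u$ and $p=p_c$, and set
$$\varepsilon=c_3u,\qquad r=p-\varepsilon,\qquad F=F_r(\beta),\qquad N=\lceil e^{2C_3/u}\rceil,\qquad v=N^{6/\varepsilon}.$$
Then $\log v\le Cu^{-2}$. By (20), $e^{-FN}v^r\le\frac12$ for small $u$.

**A tail estimate.** Let $\tau=\inf\{n:W_n>v\}$ and $x_n=e^{-Fn}\mathbb EW_n^r\ge1$. Applying (1) at time $\tau\wedge N$ gives, for $n\ge N$,
$$x_n\le\mathbb E\big[e^{-F(\tau\wedge N)}W_{\tau\wedge N}^r\big]\max_{1\le k\le N}x_{n-k}.$$
The expectation must be at least $1$, since otherwise $x_n\to0$. The event $\{\tau>N\}$ contributes at most $\frac12$ to it. Hence
$$\tfrac12\le\mathbb E[W_\tau^r;\tau\le N]\le v^{-\varepsilon}\sum_{j<N}\mathbb E[W_{j+1}^p;W_j\le v]\le CN^{-6}\sum_{j<N}\mathbb E[W_j^p;W_j\le v].$$
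On the other hand,
$$\mathbb E[W_j^p;W_j\le v]\le1+p\log v\sup_{1\le w\le v}w^p\,\mathbb P(W_j>w).$$
So for small $u$ there are $1\le j<N$ and $w\in[1,v]$ such that $\pi:=\mathbb P(W_j>w)$ satisfies $w^p\pi\ge N^4$.

Since $p\le5/3$ and $1-1/p=2/(d+2)$, this implies
$$w\pi\ge N^{12/5}\pi^{2/(d+2)},\qquad w\pi\ge N^4/v.$$
Markov's inequality gives $w\pi\le1$. Set $n=\lceil N^2/(w\pi)\rceil$. Then
$$n\le v,\qquad n^{1+d/2}\pi\to0,\qquad\lfloor n/j\rfloor\,w\pi\to\infty\qquad(u\downarrow0). \tag{21}$$

**A fractional moment.** Tile $\mathbb Z^d$ by cubes $\square_z$, $z\in\mathbb Z^d$, of side $\lceil\sqrt n\rceil$, with $0\in\square_0$. Let $\mu$ be supported in $\square_0$. Let $\mathcal A$ be the event that $W_j\circ\theta_{i,y}>w$ for some $0\le i\le n-j$ and $|y|\le R\sqrt n$. A union bound gives
$$\mathbb P(\mathcal A)\le CR^dn^{1+d/2}\pi.$$

Consider the probability measure
$$\tilde{\mathbb P}(dX,d\omega)=\prod_{i\le n}\eta_{i,X_i}\,P_\mu(dX)\,\mathbb P(d\omega).$$
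Its density factorizes over time blocks. Under it, the events $\{W_j\circ\theta_{kj,X_{kj}}>w\}$, for $0\le k<\lfloor n/j\rfloor$, are therefore independent. Each has probability $\mathbb E[W_j;W_j>w]\ge w\pi$. The marginal law of $X$ is still $P_\mu$, so the maximal inequality for $X$ gives
$$\mathbb E_\mu[W_n;\mathcal A^c]=\tilde{\mathbb P}(\mathcal A^c)\le CR^{-2}+e^{-\lfloor n/j\rfloor w\pi}.$$
By the Cauchy–Schwarz and Jensen inequalities,
$$\mathbb E_\mu W_n^{1/2}\le\mathbb P(\mathcal A)^{1/2}+\tilde{\mathbb P}(\mathcal A^c)^{1/2}.$$
Let $u\downarrow0$ and then $R\to\infty$. By (21), the supremum $\chi(u)$ of $\mathbb E_\mu W_n^{1/2}$ over such $\mu$ tends to zero.

**Coarse-graining.** Split $W_{kn}$ according to the cubes visited at times $n,2n,\dots,kn$. Subadditivity of the square root, the Markov property and translation invariance give
$$\mathbb EW_{kn}^{1/2}\le\Big(\sum_z\sup_{\mu(\square_0)=1}\mathbb E_\mu\big[Z_n(\square_z)^{1/2}\big]\Big)^k\le\Big(\sum_z\min\big(\chi(u),Ce^{-c|z|^2}\big)\Big)^k.$$
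The Gaussian bound comes from Jensen's inequality and $\mathbb E_\mu Z_n(\square_z)=P_\mu(X_n\in\square_z)$. For small $u$ the last sum is at most $e^{-1}$. Since $\mathbb E\log W_{kn}\le2\log\mathbb EW_{kn}^{1/2}$,
$$\mathfrak f(\beta_c+u)\le-2/n\le-1/v\le-\exp(-Cu^{-2}).\qquad∎$$

## Appendix: proof of (K3)

The result, and the idea of a recursion over scales, are from [J, JL4]. We include a short argument so that the paper does not depend on the preprint [JL4].

Fix $1<q<p^*\wedge2$, so that $W_n$ converges in $L^q$. Let $Y=Z_{2n}-D^nZ_n$. Its Fourier transform is
$$\hat Y(\vartheta)=\sum_{n<j\le2n}\sum_ye^{i\vartheta\cdot y}\hat D(\vartheta)^{2n-j}\,(\eta_{j,y}-1)DZ_{j-1}(y).$$
Order the sites lexicographically. Then $\hat Y(\vartheta)$ is a martingale transform of $W_{2n}-W_n$, with multipliers of modulus at most one. Burkholder's inequality gives $\sup_\vartheta\mathbb E|\hat Y(\vartheta)|^q\to0$ as $n\to\infty$.

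We have $\|Y\|_1\le S:=W_n+W_{2n}$. For fixed $\Lambda$, consider the map $g\mapsto\mathbf 1_{S\le\Lambda}\,Y*g$ from $\ell^t(\mathbb Z^d)$ to $L^t(\Omega\times\mathbb Z^d)$. Its norm is at most $\Lambda$ for $t=1$. By Plancherel's theorem, the norm tends to zero for $t=2$. By the Riesz–Thorin theorem, it tends to zero for $t=q$.

On $\{S>\Lambda\}$ we use Young's inequality and the uniform integrability of $S^q$. Altogether,
$$\mathbb E\|Y*g\|_q^q\le\varepsilon_n\|g\|_q^q\quad\text{for all }g,\qquad\text{with }\varepsilon_n\to0.$$

Write $a_k=\mathbb E\|Z_k\|_q^q$. Apply (10) at time $2n$, with $Z_{2n}=D^nZ_n+Y$. Since $\|D^n\delta_0\|_q^q\le Cn^{-\gamma_q}$,
$$a_{2n+k+1}\le Cn^{-\gamma_q}+C\varepsilon_na_k.$$
Take $n=\lfloor N/4\rfloor$ and $k=N-2n-1$. For large $N$ this gives $N^{\gamma_q}a_N\le C+\frac12\max_{k<N}k^{\gamma_q}a_k$, which proves (K3). ∎
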